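\documentclass{amsart}
\usepackage{amsthm,amssymb,enumerate}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Sb}{\mathbf{S}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\eps}{\epsilon}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\slk}{\operatorname{sl}}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[]{On the number of minimal disks \\ bounded by a knot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count, with signs, the minimal disks of each self-intersection number that are bounded by a generic knot in the boundary of a strictly convex domain in $\RR^4$ or $\HH^4$. The counts are the coefficients of the HOMFLYPT polynomial of the knot at $z=0$. The same formula holds for bumpy knots at infinity in $\HH^4$, where a formula of this kind was conjectured by Fine. We apply the result to the classical Plateau problem in $\RR^3$. For example, a generic connected sum of $n$ trefoils in $\RR^3$ bounds at least $3^n$ immersed minimal disks.
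\end{abstract}

\maketitle
\renewcommand{\thesubsection}{\thetheorem}

\section{Introduction}

The number of minimal surfaces spanning a curve changes as the curve moves, but suitable signed counts do not. Take a generic curve on the boundary of a strictly convex body in $\RR^3$, and count the embedded minimal surfaces of a fixed topological type with the sign $(-1)^{\ind}$, where $\ind$ is the index of instability. The total is $1$ for a union of disks and $0$ for every other type. This goes back to Tomi and Tromba \cite{TT} and to White \cite{W2}. Hoffman and White \cite{HW} extended it to mean convex $3$-manifolds and to surfaces with prescribed symmetries. For disks that need not be embedded, Tromba \cite{T1,T2} proved that the signed count is $1$ for a generic curve in $\RR^n$, $n\ge4$, and also in $\RR^3$ if a disk with $b$ branch points is given the weight $\pm2^b$.

These totals do not depend on how the curve is knotted, and they never force more than one solution. Fine \cite{F} saw that in dimension four the disks can be sorted by their self-intersection number $d$. He proved that the resulting counts of complete minimal disks in hyperbolic space $\HH^4$ are invariants of the knot at infinity, and he conjectured that such counts are given by the HOMFLYPT polynomial.

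In this paper we compute the counts. Let $P(a,z)$ be the HOMFLYPT polynomial, normalized by $P(\text{unknot})=1$ and $a^{-1}P(L_+)-aP(L_-)=zP(L_0)$. For a knot $K$, the specialization $P(a,0)$ is a Laurent polynomial $p_K(x)$ in $x=a^2$. We prove (Theorem~\ref{main}) that a generic knot $\Gamma$ in the boundary of a strictly convex domain in $\RR^4$ or $\HH^4$ satisfies
\begin{equation}\label{formula}
   \sum_u(-1)^{\ind(u)}x^{d(u)}=p_\Gamma(x),
\end{equation}
the sum being over all minimal disks $u$ bounded by $\Gamma$. Tromba's formula for such curves is the case $x=1$. We then prove (Theorem~\ref{infinity}) that \eqref{formula} holds for every knot at infinity in $\HH^4$ whose minimal disks are immersed and nondegenerate. This is Fine's conjecture for disks, with signs given by the index of instability. We have not compared these signs with the orientations used in \cite{F}, and we do not treat surfaces of higher genus.

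The formula also has consequences for the Plateau problem in $\RR^3$, with no convexity hypothesis. We show (Theorem~\ref{three}) that a generic curve $\Gamma\subset\RR^3$ satisfies
\[
   \sum_{u\text{ immersed}}(-1)^{\ind(u)+\slk(u)/2}=p_\Gamma(-1),
\]
where $\slk(u)$ is the linking number of $\Gamma$ with its push-off along the normal of $u$. Thus the knot type alone can force arbitrarily many solutions. A generic $(2,2n+1)$ torus knot bounds at least $2n+1$ immersed minimal disks, and a generic connected sum of $n$ trefoils bounds at least $3^n$.

The proof of \eqref{formula} follows the disks through a crossing change and sorts them into two classes according to their behavior at the crossing. Hoffman and White \cite[\S5]{HW} used a decomposition of this kind to construct helicoids with handles, and Ekholm and Shende \cite{ES} obtained skein relations from wall-crossing for holomorphic curves. Here convexity makes the two classes easy to separate (Section~\ref{bands}). We need no gluing theorem, because it is enough to change crossings that cut off an unknotted loop (Section~\ref{evaluation}).

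\section{Minimal disks in convex domains}

Throughout, $N$ is a compact domain in $\RR^4$ or $\HH^4$ whose boundary is smooth and has positive definite second fundamental form. We orient $\partial N\cong\Sb^3$ as the boundary of $N$. The open unit disk is $D$, with complex coordinate $z=re^{i\theta}$. A \emph{crosscut} is an arc in $\overline D$ that joins two points of $\partial D$.

\begin{definition}
Let $\gamma$ be a smooth immersed closed curve. A \emph{minimal disk bounded by $\gamma$} is a continuous map $u$ on $\overline D$ that is harmonic and weakly conformal in $D$, such that $u|_{\partial D}=\gamma\circ\phi$ for a monotone map $\phi$ of degree one. Disks that differ by a M\"obius transformation are identified. The curve is \emph{bumpy} if every minimal disk that it bounds is an immersion and has no nontrivial normal Jacobi field with zero boundary values.
\end{definition}

A minimal disk lies in the convex hull of its boundary, and its area is bounded in terms of the length and the diameter of its boundary. The next lemma says that the boundary values of a conformal harmonic map cannot turn back along an arc of $\partial N$.

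\begin{lemma}\label{noturn}
Let $v:\overline D\to N$ be continuous, nonconstant, harmonic and weakly conformal, with $v(\partial D)\subset\partial N$. Suppose that $v$ maps an open arc $I\subset\partial D$ into a smooth embedded open arc of $\partial N$. Then $v$ is smooth up to $I$, it is transverse to $\partial N$ along $I$, and $v|_I$ is an immersion.
\end{lemma}

\begin{proof}
Smoothness is the boundary regularity theorem for minimal surfaces (\cite{HH}, \cite[Chapter~2]{DHT}), which is local and does not require the boundary values to be monotone. By convexity and the Hopf boundary lemma, $v_r$ is transverse to $\partial N$ along $I$. By conformality, $|v_\theta|=|v_r|\ne0$.
\end{proof}

In particular, a minimal disk bounded by a curve in $\partial N$ has no boundary branch points, and its $\phi$ is a diffeomorphism.

We will use the following standard form of compactness. It does not involve $N$.

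\begin{lemma}\label{compact}
Let $\gamma_i$ be closed curves with bounded Lipschitz constants that converge uniformly to $\gamma$. Let $u_i$ be minimal disks with boundary values $\gamma_i\circ\phi_i$. After passing to a subsequence, $\phi_i$ converges pointwise to a monotone map $\phi$, and $u_i$ converges smoothly on compact subsets of $D$ to a weakly conformal harmonic map $v$ that is continuous on $\overline D$. For $\zeta\in\partial D$:
\begin{enumerate}[\upshape(1)]
\item If $\phi$ is continuous at $\zeta$, then $u_i(z_i)\to v(\zeta)=\gamma(\phi(\zeta))$ whenever $z_i\to\zeta$.
\item If $\phi$ jumps at $\zeta$, then $\gamma(\phi(\zeta-))=\gamma(\phi(\zeta+))=v(\zeta)$. There are crosscuts whose images under $u_i$ shrink to $v(\zeta)$, and at whose endpoints the values of $\phi_i$ tend to $\phi(\zeta-)$ and $\phi(\zeta+)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The energies are bounded and the ambient curvature is nonpositive. So the subsequence exists, by Helly's theorem and the interior estimates for harmonic maps. By the Courant--Lebesgue lemma, there are arbitrarily small circular crosscuts about $\zeta$ whose images under $u_i$ are arbitrarily short. This gives (2). The convex hull property, applied to the regions cut off by these crosscuts, gives (1). The same argument applied to $v$ shows that $v$ is continuous.
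\end{proof}

\begin{corollary}\label{pinch}
Suppose that $\gamma_i\to\gamma$ smoothly, where $\gamma$ is an immersion with at most one double point. After passing to a subsequence, one of the following holds.
\begin{enumerate}[\upshape(1)]
\item Suitably parametrized, the $u_i$ converge smoothly on $\overline D$ to a minimal disk bounded by $\gamma$.
\item The $u_i$ \emph{pinch}: there are crosscuts whose images shrink to the double point and whose endpoints lie on the two different branches there.
\end{enumerate}
\end{corollary}

\begin{proof}
Normalize $\phi_i$ to fix three points. If $\phi$ is continuous, then the convergence is uniform, and it is smooth by the boundary estimates. Otherwise $\phi$ has a jump. By the normalization, the jump is not the whole circle, so it joins the two preimages of the double point.
\end{proof}

\section{A polynomial invariant}

Let $\gamma$ be an immersed curve in $\partial N$ with a framing, that is, a nowhere zero normal vector field tangent to $\partial N$. Let $u$ be an immersed minimal disk bounded by $\gamma$. By transversality, the framing projects to a nowhere zero section of the normal bundle of $u$ over $\partial D$. Let $e(u)$ be the number of zeros, counted with sign, of an extension of this section to $D$.

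Suppose that $\gamma$ is embedded, and let $\ell$ be the linking number of $\gamma$ with its push-off along the framing. Intersecting $u$ with its own push-off gives
\begin{equation}\label{euler}
   \ell=2d(u)+e(u).
\end{equation}
Here $d(u)$ is the self-intersection number, i.e., the signed number of double points of a generic perturbation of $u$.

The number $e(u)$ is constant along paths of immersed disks, so we need to know that branch points can be avoided. For unconstrained curves in $\RR^n$, this is part of the index theorem of B\"ohme and Tromba \cite{BT}. We include a proof that covers our setting. Let $\mathcal A$ be the Banach manifold of $C^k$ immersions $\Sb^1\to\partial N$, where $k$ is large.

\begin{proposition}\label{branch}
The set of pairs $(\gamma,u)$, where $\gamma\in\mathcal A$ and $u$ is a minimal disk bounded by $\gamma$ that has a branch point, is covered by countably many Banach manifolds whose projections to $\mathcal A$ are Fredholm of index at most $-2$.
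\end{proposition}

\begin{proof}
Let $u$ have branch points $p_1,\dots,p_b$ of orders $m_1,\dots,m_b$, and put $m=\sum m_j$. Each nearby pair $(\gamma,\phi)$, with $\phi$ a $C^{2,\alpha}$ diffeomorphism fixing three points, determines a unique harmonic map with boundary values $\gamma\circ\phi$. This map, which we also call $u$, depends differentiably on $(\gamma,\phi)$. A holomorphic quadratic differential on $D$ that is real along $\partial D$ vanishes. Hence $u$ is conformal if and only if the function $h=\langle u_r,u_\theta\rangle$ vanishes on $\partial D$. The nearby minimal disks with the same branching orders are therefore zeros of
\[
  \Phi(\gamma,\phi,p_1,\dots,p_b)
   =\Bigl(h,\ \bigl(\nabla_z^{\,i-1}u_z(p_j)\bigr)_{1\le i\le m_j,\ 1\le j\le b}\Bigr).
\]

The derivative of $h$ with respect to $\phi$ has the same principal part as a positive multiple of the Dirichlet-to-Neumann operator. Allowing for the three-point condition, the derivative of $\Phi$ with respect to $(\phi,p_1,\dots,p_b)$ is thus Fredholm of index $2b-8m-3$.

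\begin{claim}
The cokernel of the full derivative of $\Phi$ has dimension at most $4m+3$.
\end{claim}

Granting the claim, compose $\Phi$ with a projection onto the range of its derivative. The zero set of the composition is a manifold near the given point, and it projects to $\mathcal A$ with index at most $2b-4m\le-2$. Countably many such neighborhoods suffice, by separability of the space of solutions in the $C^{2,\alpha}$ topology. So the proposition follows.

\begin{proof}[Proof of claim]
Let $L$ be the linearized harmonic map operator along $u$. An element of the cokernel consists of a function $f$ on $\partial D$, regular by ellipticity, and a distribution
\[
  T(\xi)=\operatorname{Re}\sum_{i,j}\langle c_{ij},\nabla_z^{\,i}\xi(p_j)\rangle,
\]
where the inner product is extended complex bilinearly. Varying $\gamma$ gives
\[
  \int_{\partial D}f\bigl(\langle\nabla_r\xi,u_\theta\rangle
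      +\langle u_r,\nabla_\theta\xi\rangle\bigr)\,d\theta+T(\xi)=0
\]
for every solution of $L\xi=0$ whose boundary values are tangent to $\partial N$. Varying $p_j$ gives $\langle c_{m_jj},A_j\rangle=0$, where $u_z=A_j(z-p_j)^{m_j}+\cdots$.

Let $\eta$ solve $L\eta=T$ with boundary values $fu_\theta$. By Green's formula,
\begin{equation}\label{cauchy}
   \nabla_r\eta=\nabla_\theta(fu_r)+\mu\,\mathbf n\quad\text{on }\partial D,
\end{equation}
where $\mathbf n$ is the unit normal of $\partial N$ and $\mu$ is a function.

The quadratic differential $q=\langle\nabla_z\eta,u_z\rangle\,dz^2$ is holomorphic away from the $p_j$. The leading term of $\nabla_z\eta$ at $p_j$ is a multiple of $c_{m_jj}(z-p_j)^{-m_j-1}$. Thus $q$ has at most a simple pole there, and its residue is a multiple of $\langle c_{m_jj},A_j\rangle=0$. By \eqref{cauchy} and the conformality of $u$, we have on $\partial D$
\[
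 \langle\nabla_r\eta,u_\theta\rangle+\langle u_r,\nabla_\theta\eta\rangle=0,
 \qquad
 \langle\nabla_r\eta,u_r\rangle-\langle\nabla_\theta\eta,u_\theta\rangle
    =\mu\langle\mathbf n,u_r\rangle .
\]
The first identity says that $q$ is real along $\partial D$, so $q=0$. The second identity and Lemma~\ref{noturn} then give $\mu=0$.

Since $q=0$, the normal part of $\eta$ is a Jacobi field away from the $p_j$. It vanishes on $\partial D$. So does its normal derivative, by \eqref{cauchy} and the identity $\nabla_\theta u_r=\nabla_ru_\theta$. By unique continuation, it vanishes identically.

Thus $\eta=\operatorname{Re}(Fu_z)$. Because $q=0$, the vector field $F\,\partial/\partial z$ is meromorphic. It is tangent to $\partial D$, and its pole at $p_j$ has order at most $2m_j$. Such vector fields form a real vector space of dimension $4m+3$, and $\eta$ determines $f$ and $T$.
\end{proof}
This completes the proof of the proposition.
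\end{proof}

For immersed disks we use White's degree theory \cite{W1}, in the following form. The pairs $(\gamma,u)$ with $u$ immersed form a Banach manifold. Its projection to $\mathcal A$ is Fredholm of index $0$, and the regular points are the disks without Jacobi fields. Over a path transverse to the projection, consider a compact arc of disks with regular endpoints. The signs $(-1)^{\ind}$ at the endpoints are equal if the endpoints lie over different ends of the path, and opposite if they lie over the same end. Restricting the curves to $\partial N$ changes nothing here, since by Lemma~\ref{noturn} every normal variation of the boundary of $u$ is induced by a variation in $\partial N$.

By the Sard--Smale theorem, a generic curve in $\partial N$ is bumpy, and no curve in a generic path bounds a branched disk. By Corollary~\ref{pinch}, the bumpy knots form an open set, and each of them bounds finitely many minimal disks.

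\begin{definition}
Let $\gamma$ be a framed immersed curve in $\partial N$, and let $\Cc$ be a compact and open subset of the set of minimal disks that it bounds. Perturb $\gamma$ slightly to a bumpy curve, and put
\[
    n(\Cc)=\sum_u(-1)^{\ind(u)}x^{-e(u)/2},
\]
where $u$ ranges over the disks near $\Cc$ bounded by the perturbed curve. If $\gamma$ is embedded, we also put
\[
   \Dd(\Cc)=x^{\ell/2}\,n(\Cc)=\sum_u(-1)^{\ind(u)}x^{d(u)}.
\]
\end{definition}

\begin{proposition}\label{invariance}
The quantity $n(\Cc)$ does not depend on the perturbation. Suppose that $\gamma_t$, $0\le t\le1$, is a smooth family of framed immersed curves in $\partial N$. Let $\Cc$ be a compact and open subset of
\[
  \{(t,u): u\text{ is a minimal disk bounded by }\gamma_t\},
\]
with slices $\Cc_t$. Then $n(\Cc_0)=n(\Cc_1)$.
\end{proposition}

\begin{proof}
The equation $h=0$ is Fredholm, and hence locally proper. So $\Cc$ has a closed neighborhood $U$ with the following property: for every sufficiently small perturbation of the family, the solutions in $U$ form a compact subset of the interior of $U$. For a generic perturbation, they are all immersed and they form a compact $1$-manifold. The number $e$ is constant on each component, so the signs at the endpoints give $n(\Cc_0)=n(\Cc_1)$. The first assertion is the case of a constant family.
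\end{proof}

If $\Gamma\subset\partial N$ is a knot, the set of all its minimal disks is compact. We write $\Dd(\Gamma)$ for the count of this set.

\begin{corollary}\label{isotopy}
$\Dd(\Gamma)$ depends only on the knot type of $\Gamma$, and it equals $1$ for the unknot.
\end{corollary}

\begin{proof}
The first statement follows from Corollary~\ref{pinch} and Proposition~\ref{invariance}. For the second, intersect $\partial N$ with a totally geodesic $2$-plane through an interior point of $N$. The resulting convex curve is unknotted. It bounds only the planar disk, which is embedded and strictly stable.
\end{proof}

\section{Counting disks in the presence of a thin band}\label{bands}

The following example shows what has to be understood.

\medskip
\noindent{\bf Example.} Let $\Gamma_-$ and $\Gamma_+$ be the two unknots that have a diagram with a single crossing. Changing the crossing from negative to positive increases $\ell$ by $2$. If every disk survived the change, we would get $\Dd(\Gamma_+)=x\,\Dd(\Gamma_-)$, whereas both counts equal $1$. So some disks must pinch, and their contribution must make up the difference.
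\medskip

We will deform the curve so that the disks that can pinch are separated from the others by a definite gap.

\stepcounter{theorem}
\subsection{The curves}
Let $K_+$ and $K_-$ be knots that differ at one crossing. Let $K_1\cup K_2$ be the link obtained by the oriented smoothing of that crossing, and let $\lambda$ be its linking number. \emph{In this section we assume that $K_2$ is unknotted.}

The knots $K_\pm$ are obtained by joining $K_1$ to $K_2$ with a half-twisted band. Let $\alpha\subset\partial N$ be the core of the band. It is an arc from a point $\alpha(0)\in K_1$ to a point $\alpha(1)\in K_2$, and it is otherwise disjoint from the link. Let $\alpha^\circ$ be its interior and $p$ its midpoint.

Choose normal vector fields $\nu_s$ along $\alpha$, $-1\le s\le1$, with the following properties.
\begin{itemize}
\item They do not depend on $s$ near the ends of $\alpha$, and at the ends they are tangent to $K_1$ and $K_2$.
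\item The fields $\nu_{1}$ and $\nu_{-1}$ describe the bands for $K_+$ and $K_-$.
\item The only zero of the family is a transverse zero at $p$ when $s=0$.
\end{itemize}
For small $w>0$, delete short arcs of $K_1$ and $K_2$ around the ends of $\alpha$, insert the two \emph{edges} $\exp(\pm w\nu_s)$, and round the corners. Call the resulting curve $\Gamma(w,s)$. As $s$ goes from $-1$ to $1$, it changes from $K_-$ to $K_+$ by a single crossing change at $p$.

Since $K_2$ is unknotted, there is a smooth family of unknots $K_2^t\subset\partial N$, $0\le t<1$, such that:
\begin{itemize}
\item $K_2^0=K_2$;
\item each $K_2^t$ meets $\alpha$ only at $\alpha(1)$, and its tangent there does not depend on $t$;
\item as $t\to1$, the $K_2^t$ are nearly round circles that shrink to $\alpha(1)$.
\end{itemize}
We allow $K_2^t$ to pass through $K_1$, but only by finitely many crossing changes. Replacing $K_2$ by $K_2^t$ in the construction, we get curves $\Gamma(w,s,t)$. For each $t_1<1$ and all sufficiently small $w$, these form a smooth family for $|s|\le1$, $0\le t\le t_1$.

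As $w\to0$, the curves converge uniformly to the closed curve that runs around $K_1$, along $\alpha$, around $K_2^t$, and back along $\alpha$.

Let $S$ be the closed convex hull of $K_1\cup\bigcup_tK_2^t$. By strict convexity, $S$ is disjoint from $\alpha^\circ$. Fix $r>0$ so small that $B(p,2r)$ is disjoint from $S$, that $\alpha\cap B(p,2r)$ is a nearly straight arc, and that
\[
   F=\dist(\cdot,\alpha)^2-\tfrac14\dist(\cdot,p)^2
\]
is subharmonic on every minimal surface in $B(p,2r)$. The last condition holds for small $r$. Indeed, near $p$ the trace of the Hessian of $\dist(\cdot,\alpha)^2$ on any $2$-plane is at least $2-o(1)$, while that of $\frac14\dist(\cdot,p)^2$ is $1+o(1)$.

\begin{definition}
For a minimal disk $u$, let $G(u)$ be the maximum over $\overline D$ of $\dist(u,S\cup\alpha)$. We call $u$ \emph{thin} if $G(u)<r/8$ and \emph{thick} if $G(u)>r/4$.
\end{definition}

\begin{proposition}\label{gap}
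If $t_1$ is sufficiently close to $1$, and $w$ is then chosen sufficiently small, the following hold for $|s|\le1$ and $0\le t\le t_1$.
\begin{enumerate}[\upshape(1)]
\item Every minimal disk bounded by $\Gamma(w,s,t)$ is thin or thick.
\item Every minimal disk bounded by $\Gamma(w,s,t_1)$ is thin.
\item There is a $\delta>0$ such that no thick disk has a crosscut that joins the two edges and whose image lies in $B(p,\delta)$.
\item Every thin disk has a crosscut that joins the two edges and whose image lies in $B(p,r)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider disks $u_i$ bounded by $\Gamma(w_i,s_i,t_i)$, where $w_i\to0$ and $t_i\to t\in[0,1]$. Suppose that $G(u_i)$ is bounded away from $0$. After a M\"obius transformation and passage to a subsequence, $u_i(0)$ converges to a point $y\notin S\cup\alpha$. The convex hull of $S\cup\alpha$ meets $\partial N$ only in points of $S\cup\alpha$, so $y$ is an interior point of $N$.

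Let $v$ be the limit given by Lemma~\ref{compact}. Then $v(0)=y$ and $v(\partial D)\subset(S\cup\alpha)\cap\partial N$, so $v$ is not constant. Since $S$ is convex and $y\notin S$, the set $v(\partial D)$ contains a point of $\alpha^\circ$.

\begin{claim}
We have $t<1$, $\alpha\subset v(\partial D)$, and $G(v)\ge r/2$.
\end{claim}

\begin{proof}[Proof of claim]
Let $I$ be a component of $\partial D\cap v^{-1}(\alpha^\circ)$. By Lemma~\ref{noturn}, $v|_I$ is an immersion. So $I$ is a proper arc, and $v$ is strictly monotone on it. The endpoints of $I$ are mapped to ends of $\alpha$, and by monotonicity they are mapped to different ends. Hence $v(I)=\alpha^\circ$.

If $t=1$, then $v(\partial D)\subset K_1\cup\alpha$. The same argument then applies with $\alpha^\circ$ replaced by an open arc that extends slightly beyond $\alpha(1)$. It shows that $v(\partial D)$ contains that longer arc, which is impossible. So $t<1$.

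Suppose that $G(v)<r/2$. On the boundary of the region $v^{-1}(B(p,r))$, the map $v$ takes values either in $\alpha$, or in $\partial B(p,r)$ within distance $r/2$ of $\alpha$. In both cases $F\circ v\le0$. By the maximum principle, $F\circ v\le0$ throughout the region. But at a point of $I$ where $v=p$, the vector $v_r$ is nonzero and orthogonal to $\alpha$. Hence $F\circ v>0$ at nearby points on the same radius, a contradiction.
\end{proof}

Statements (1) and (2) follow from the claim, by arguing by contradiction and using $\liminf G(u_i)\ge G(v)$.

Suppose that (3) fails. Then we can choose the $u_i$ to be thick and to have crosscuts joining the two edges whose images shrink to $p$. Choose points $\zeta_1,\zeta_2\in\partial D$ at which $\phi$ is continuous, such that $v(\zeta_1)$ and $v(\zeta_2)$ lie in $\alpha^\circ$ on opposite sides of $p$. For large $i$, the crosscut separates $\zeta_1$ from $\zeta_2$. It therefore meets the union $\sigma$ of the radii from $0$ to $\zeta_1$ and $\zeta_2$. By Lemma~\ref{compact}, $u_i\to v$ uniformly on $\sigma$, and so $p\in v(\sigma)$. This is impossible, because $v$ maps $D$ into the interior of $N$.

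For (4), let $\tau$ be the parameter of the nearest point of $\alpha$, defined on $B(p,2r)$. Choose a regular value $\tau_0$ of $\tau\circ u$ very close to $\tau(p)$. Each edge meets $\{\tau=\tau_0\}$ once, transversally. Follow the level curve $\{\tau\circ u=\tau_0\}$ from one edge. Since $u$ is thin, the image of this curve stays within distance $r/8$ of $\alpha$, and therefore within $B(p,r/4)$. So the curve must end on the other edge.
\end{proof}

\begin{theorem}\label{skein}
If $K_2$ is unknotted, then
\[
   \Dd(K_+)=x\,\Dd(K_-)+(1-x)\,x^{\lambda}\,\Dd(K_1).
\]
\end{theorem}

\begin{proof}
Fix $t_1$ and $w$ as in Proposition~\ref{gap}, and frame the curves continuously. By statement (1), the thin disks and the thick disks form open and closed subsets of the space of all disks. Let $\Cc_\pm^{\rm thin}$ and $\Cc_\pm^{\rm thick}$ be the two classes for the curve $\Gamma(w,\pm1,0)$.

First let $s$ vary, with $t=0$. The only double point that occurs is $p$. By statement (3), thick disks cannot pinch there. Hence they form a compact family, by Corollary~\ref{pinch}, and Proposition~\ref{invariance} applies to them. The crossing change increases $\ell$ by $2$, so
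\begin{equation}\label{thick}
   \Dd(\Cc_+^{\rm thick})=x\,\Dd(\Cc_-^{\rm thick}).
\end{equation}

Now fix $s=\pm1$ and let $t$ go from $0$ to $t_1$. The only double points that occur are intersections of $K_1$ with $K_2^t$, and these lie outside $B(p,2r)$. A crosscut from $K_1$ to $K_2^t$ must meet the crosscut given by statement (4). So thin disks cannot pinch, and Proposition~\ref{invariance} applies to them.

Each passage of $K_2^t$ through $K_1$ changes $\ell/2$ and the linking number of $K_1$ with $K_2^t$ by the same amount. At $t=t_1$, that linking number is $0$ and the curve has the knot type of $K_1$. Moreover all of its disks are thin, by statement (2). Thus
\begin{equation}\label{thin}
   \Dd(\Cc_+^{\rm thin})=\Dd(\Cc_-^{\rm thin})=x^\lambda\,\Dd(K_1).
\end{equation}
Since $\Dd(K_\pm)=\Dd(\Cc_\pm^{\rm thick})+\Dd(\Cc_\pm^{\rm thin})$, the theorem follows from \eqref{thick} and \eqref{thin}.
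\end{proof}

\section{Evaluating the invariant}\label{evaluation}

The lowest order term in $z$ of the HOMFLYPT polynomial of the link $K_1\cup K_2$ is $z^{-1}(a^{-1}-a)a^{2\lambda}p_{K_1}p_{K_2}$; see \cite{LM}. Hence
\begin{equation}\label{homfly}
   p_{K_+}=x\,p_{K_-}+(1-x)\,x^\lambda\,p_{K_1}\,p_{K_2}.
\end{equation}
When $K_2$ is unknotted, this is the relation in Theorem~\ref{skein}.

\begin{theorem}\label{main}
Let $N$ be a smooth, compact, strictly convex domain in $\RR^4$ or $\HH^4$. The bumpy knots are open and dense among the smooth knots in $\partial N$. Each bumpy knot $\Gamma$ bounds finitely many minimal disks, and
\[
   \sum_u(-1)^{\ind(u)}x^{d(u)}=p_\Gamma(x).
\]
\end{theorem}

\begin{proof}
It remains to show that $\Dd(K)=p_K$ for every knot type $K$. We use a variant of the usual induction on descending diagrams.

Take an oriented diagram of $K$ with a base point, and traverse it. Call a crossing \emph{bad} if it is first met as an undercrossing. We argue by induction on the number of crossings and, for a fixed number of crossings, on the number of bad ones. If there is no bad crossing, then $K$ is the unknot and Corollary~\ref{isotopy} applies.

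Otherwise, let $c$ be the bad crossing whose \emph{second} visit comes first. Smooth $c$. Let $K_2$ be the component traced between the two visits to $c$, and let $K_1$ be the other component. Every self-crossing of $K_2$ is visited twice before the second visit to $c$, so none of them is bad. Thus $K_2$ has a descending diagram and is unknotted.

By Theorem~\ref{skein} and \eqref{homfly}, the invariants $\Dd$ and $p$ satisfy the same relation among $K$, the knot $K'$ obtained by changing $c$, and $K_1$. The diagram of $K'$ has fewer bad crossings than that of $K$, and the diagram of $K_1$ has fewer crossings. So $\Dd$ and $p$ agree on $K'$ and $K_1$, and therefore on $K$.
\end{proof}

\begin{corollary}
If $p_\Gamma(x)=\sum c_kx^k$, then a bumpy knot $\Gamma\subset\partial N$ bounds at least $|c_k|$ minimal disks with self-intersection number $k$. If $c_k<0$, at least $|c_k|$ of them are unstable.
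\end{corollary}

For example, \eqref{homfly} gives $p=(n+1)x^n-nx^{n+1}$ for the positive $(2,2n+1)$ torus knot. The polynomial $p$ is multiplicative under connected sum. So the connected sum of $n$ right-handed trefoils has $p=(2x-x^2)^n$, and it bounds at least $3^n$ minimal disks.

\section{The Plateau problem in $\RR^3$}

In $\RR^3$, simple interior branch points persist under perturbation of the boundary. B\"ohme and Tromba \cite{BT} proved that there is an open and dense set of smooth Jordan curves $\Gamma\subset\RR^3$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item $\Gamma$ bounds finitely many minimal disks.
\item These disks have no boundary branch points, and their interior branch points are simple.
\item Each disk is nondegenerate among disks of its branching type. That is, every infinitesimal deformation as a minimal disk bounded by $\Gamma$ that preserves the branch points (allowing them to move) comes from a M\"obius transformation.
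\end{enumerate}
We call such curves \emph{generic}. For a minimal disk $u$ bounded by $\Gamma$, let $b(u)$ be the number of branch points. The unit normal $\mathbf n$ of $u$ extends smoothly across them. Let $\slk(u)$ be the linking number of $\Gamma$ with its push-off along $\mathbf n$.

\begin{theorem}\label{three}
Let $\Gamma\subset\RR^3$ be a generic curve. There are signs $\varepsilon(u)=\pm1$, equal to $(-1)^{\ind(u)}$ when $u$ is immersed, such that
\[
   \sum_u\varepsilon(u)\,x^{\slk(u)/2}\,\bigl(x^{1/2}+x^{-1/2}\bigr)^{b(u)}=p_\Gamma(x).
\]
In particular,
\[
   \sum_{u\text{ immersed}}(-1)^{\ind(u)+\slk(u)/2}=p_\Gamma(-1),
\]
and $\Gamma$ bounds at least $|p_\Gamma(-1)|$ immersed minimal disks.
\end{theorem}

Setting $x=1$ gives a formula of the kind found by Tromba \cite{T2}. We have $|p_\Gamma(-1)|=2n+1$ for the $(2,2n+1)$ torus knot, and $|p_\Gamma(-1)|=3^n$ for a connected sum of $n$ trefoils.

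\begin{proof}
Let $f$ be a smooth function on $\RR^3$ with positive definite Hessian, and let $\Gamma_\eps\subset\RR^4$ be the graph of $\eps f$ over $\Gamma$. For $\eps\ne0$, this curve lies in the boundary of a strictly convex domain. We fix the sign of $\eps$ so that the projection of that boundary to $\RR^3$ preserves orientation near $\Gamma_\eps$.

By Corollary~\ref{pinch}, for small $\eps$ every minimal disk bounded by $\Gamma_\eps$ is close to one of the disks $u$ bounded by $\Gamma$. We will show that the disks close to $u$ are immersed and nondegenerate, and that their contribution to $\Dd(\Gamma_\eps)$ is the term corresponding to $u$ in the theorem. The first formula then follows from Theorem~\ref{main}, and the second follows by setting $x=-1$.

Suppose first that $u$ is immersed. Its Jacobi operator in $\RR^4$ is the direct sum of its Jacobi operator in $\RR^3$ and the Laplacian. So exactly one disk near $u$ is bounded by $\Gamma_\eps$, and it has the same index as $u$. For the framing given by $\mathbf n$ it has $e=0$, so $d=\slk(u)/2$ by \eqref{euler}.

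Now suppose that $u$ has branch points $p_1,\dots,p_b$. Let $\gamma$ parametrize $\Gamma$, and let $u|_{\partial D}=\gamma\circ\phi_0$. For $\phi$ near $\phi_0$, normalized at three points, let $(u_\phi,\eps g_\phi)$ be the harmonic extension of $(\gamma\circ\phi,\eps f\circ\gamma\circ\phi)$. Let $Q\,dz^2$ be its Hopf differential. We must solve $Q=0$. We write $\partial=\partial/\partial z$.

\smallskip
\emph{Step 1: there are $2^b$ solutions.}
For each $j$, choose orthonormal coordinates $x_1,x_2,x_3$ in $\RR^3$ such that, for the map $u$ and with $\omega=x_1+ix_2$, the function $\partial\omega$ has a simple zero at $p_j$ while $\partial\bar\omega$ and $\partial x_3$ vanish there to higher order. For the map $u_\phi$, the function $\partial\omega$ has a unique zero $p_j(\phi)$ near $p_j$. Put
\[
   y_j(\phi)=\partial x_3(p_j(\phi)),\qquad c_j(\phi)=\partial g_\phi(p_j(\phi)).
\]
The restriction of $f$ to $\Gamma$ can be perturbed freely, so we may assume that $c_j(\phi_0)\ne0$ for all $j$ and all $u$. Since $Q=\partial\omega\,\partial\bar\omega+(\partial x_3)^2+\eps^2(\partial g_\phi)^2$, we have
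\begin{equation}\label{reduced}
    Q(p_j(\phi))=y_j^2+\eps^2c_j^2 .
\end{equation}

Let $V$ be the space of complex polynomials of degree less than $b$, and let $\widetilde Q$ be the class of $Q$ modulo $V$. Then $Q=0$ if and only if $\widetilde Q=0$ and the numbers \eqref{reduced} vanish.

At $\eps=0$ and $\phi=\phi_0$, the derivative of $\phi\mapsto Q$ is Fredholm of index $0$. Hence so is the derivative of $\phi\mapsto(y,\widetilde Q)$. Consider a variation in the kernel of the latter. It has $\delta Q\in V$, and $\delta Q(p_j)=0$ by \eqref{reduced}. So $\delta Q=0$. Differentiating $\delta Q$ at $p_j$ shows that $\delta(\partial\bar\omega)(p_j)=0$, and $\delta y_j=0$ means that $\delta(\partial x_3)(p_j)=0$. Thus the variation preserves the branch points, and it is zero by (iii).

We can therefore solve $\widetilde Q=0$ for $\phi$ as a function of $(y,\eps)$, $y\in\CC^b$. The remaining equations are $y_j=\pm i\eps c_j(y,\eps)$. By the implicit function theorem, they have exactly one small solution for each of the $2^b$ choices of signs.

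\smallskip
\emph{Step 2: the solutions are immersed, and $e$ takes the values $\pm1\pm\dots\pm1$.}
Near $p_j$, put $\xi=x_3+ix_4$ and $\zeta=z-p_j(\phi)$. If $y_j=i\eps c_j$, then
\[
  \partial\omega=A\zeta+O(|\zeta|^2),\quad
  \partial\xi=2i\eps c_j+O(|\eps\zeta|+|\zeta|^2),\quad
  \partial\bar\xi=O(|\eps\zeta|+|\zeta|^2),
\]
with $A$ bounded away from $0$. The equation $\partial\omega\,\partial\bar\omega=-\partial\xi\,\partial\bar\xi$ shows that $\partial\bar\omega$ is small compared with $|\eps|+|\zeta|$.

So the solution is immersed near $p_j$, and its tangent planes are uniformly close to those of the complex curve $(\omega,\xi)=(\frac12A\zeta^2,\,2i\eps c_j\zeta)$. On this curve, the normal component of $\partial/\partial x_3$ has exactly one zero, and that zero is simple. If $y_j=-i\eps c_j$, the model is the image of such a curve under $x_4\mapsto-x_4$, so the zero has the opposite sign.

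Away from the $p_j$, the vector $\mathbf n$ is nearly normal to the solution, and near $p_j$ it is close to $\pm\partial/\partial x_3$. Hence, for the framing given by $\mathbf n$, we have $e=\sigma_1+\dots+\sigma_b$, where $(\sigma_1,\dots,\sigma_b)$ runs once through $\{\pm1\}^b$ as we run through the solutions.

\smallskip
\emph{Step 3: the solutions are nondegenerate, and their indices have the same parity.}
The boundary function $h=\langle u_r,u_\theta\rangle$ is linearly equivalent to $Q$. Up to a positive weight, it is the gradient of the Dirichlet energy of the harmonic extension, regarded as a function of $\phi$. At an immersed minimal disk, the Hessian of this function modulo the M\"obius group has the same index and nullity as the second variation of area; see \cite{T1}, and compare \cite{EM}. So $(-1)^{\ind}$ is the local degree of the equation $Q=0$ at a nondegenerate solution.

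By Step 1, that local degree is a fixed sign $\varepsilon(u)$ times the sign of the Jacobian of the map $y\mapsto(y_j^2+\eps^2c_j^2)_j$. At each solution, the derivative of this map is multiplication of the $j$th coordinate by $2y_j$, up to an error $O(\eps^2)$. Since $|y_j|$ is comparable to $|\eps|$, the Jacobian is positive. Thus all $2^b$ solutions are nondegenerate and have $(-1)^{\ind}=\varepsilon(u)$.

\smallskip
By \eqref{euler} and Step 2, their total contribution is
\[
  \varepsilon(u)\sum_\sigma x^{(\slk(u)-\sigma_1-\dots-\sigma_b)/2}
  =\varepsilon(u)\,x^{\slk(u)/2}\bigl(x^{1/2}+x^{-1/2}\bigr)^b.\qedhere
\]
\end{proof}

\section{Knots at infinity in $\HH^4$}

Let $K$ be a smooth knot in the sphere at infinity of $\HH^4$. Fix an origin $o$, and let $B_R$ be the ball of radius $R$ about $o$. Let $C$ be the union of the geodesic rays from $o$ to $K$, and put $K_R=C\cap\partial B_R$.

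\begin{definition}
A \emph{complete minimal disk bounded by $K$} is a proper, weakly conformal, harmonic map $u:D\to\HH^4$ that maps the complement of a compact set diffeomorphically onto a normal graph over an end of $C$, where the graph tends to zero in $C^1$ at infinity. The knot $K$ is \emph{bumpy} if every such disk is immersed and has no nontrivial bounded normal Jacobi field.
\end{definition}

The condition at infinity holds for any minimal disk that, in the ball model, is $C^2$ and embedded near its boundary and meets the sphere orthogonally along $K$. The index of a complete disk is the supremum of the indices of its compact subdomains.

\begin{theorem}\label{infinity}
A bumpy knot $K$ at infinity bounds finitely many complete minimal disks in $\HH^4$. They have finite index, and
\[
   \sum_u(-1)^{\ind(u)}x^{d(u)}=p_K(x).
\]
\end{theorem}

\begin{proof}
We compare these disks with the disks bounded by $K_R$. We write $K_\infty=K$. All H\"older norms are taken uniformly over unit balls.

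\begin{claim}
For each $\eta>0$ there is an $R_0$ with the following property. If $R_0+1\le R\le\infty$, then the part outside $B_{R_0}$ of any minimal disk bounded by $K_R$ is a single normal graph over $C$ with $C^{2,\alpha}$ norm less than $\eta$.
\end{claim}

\begin{proof}[Proof of claim]
Since $K$ is smooth, it is touched at each point, from each normal direction, by a round ball of fixed small radius in the sphere at infinity whose interior misses $K$. The corresponding open half-spaces miss the convex hull of $K\cup\{o\}$, and this hull contains all the disks. It follows that, at distance $\rho$ from $o$, the disks lie within $O(e^{-\rho})$ of $C$. Far from $o$, the cone $C$ is locally close to a totally geodesic plane, and $K_R$ is locally close to a horocycle in that plane.

We use the area estimate of \cite{EWW,CG}. Let $M$ be a compact minimal surface and let $y$ be any point. Let $\Lambda(y)$ be the length of the radial projection of $\partial M$ to the unit tangent sphere at $y$. Then
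\begin{equation}\label{visual}
   \area(M\cap B(y,s))\le\tfrac12\,\Lambda(y)\sinh^2s .
\end{equation}
To see this, put $\rho=\dist(\cdot,y)$ and apply the divergence theorem to the function $\chi(\rho)$ with $\chi'(\rho)=\sinh\rho/\sinh^2\max(\rho,s)$. Its Laplacian on $M$ is nonnegative, and it is at least $2/\sinh^2s$ in $B(y,s)$. Its flux through $\partial M$ is at most $\Lambda(y)$. By exhaustion, \eqref{visual} also holds for complete disks.

Let $y$ be a point of one of the disks, far from $o$. In the upper half-space model, rescale so that $y$ is at height $1$. Then $K_R$ is close to a horizontal line on large compact sets. The rest of $K_R$ contributes little to $\Lambda(y)$, because its Euclidean length in balls grows at most linearly with the radius. Hence $\Lambda(y)\le\pi+o(1)$ if $y\in K_R$, and $\Lambda(y)\le2\pi+o(1)$ if $y$ is at least a fixed distance from $K_R$.

By \eqref{visual} and Allard's boundary and interior regularity theorems \cite{A1,A2}, the disk is near $y$ a smooth graph of multiplicity one, with uniform estimates. Since it is close to $C$, it is locally a small normal graph over $C$. The projection to $C$ is therefore a covering. It has degree one, because it has degree one on the boundary.
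\end{proof}

Inside $\partial B_{R_0}$, Corollary~\ref{pinch} applies. So the set of complete disks is compact. Likewise, as $R\to\infty$, any sequence of disks bounded by $K_R$ has a subsequence that converges to a complete disk. By the claim, the convergence is uniform in $C^{2,\alpha}$ up to the boundary.

Let $u$ be a complete disk and let $J$ be its Jacobi operator. At infinity, $J=\Delta^\perp-2+o(1)$. We assert that, for large $R\le\infty$ and small $|\mu|$, the Dirichlet problem for $J+\mu$ on $u^{-1}(B_R)$ has uniformly bounded inverse. Otherwise there would be approximate solutions with supremum $1$, for parameters $R\to\infty$ and $\mu\to0$. By the maximum principle, they would nearly attain that supremum in a fixed compact set. A subsequence would then converge to a nontrivial bounded Jacobi field on $u$, contrary to hypothesis.

This estimate has three consequences.
\begin{itemize}
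\item The disk $u$ is isolated. So there are finitely many complete disks.
\item The index of $u^{-1}(B_R)$ is constant for large $R$, and it is unchanged by uniformly small perturbations.
\item By the implicit function theorem, for large $R$ exactly one disk bounded by $K_R$ lies in a fixed small $C^{2,\alpha}$ neighborhood of $u$.
\end{itemize}
The disk in the last statement is immersed and nondegenerate, and it has the same index and the same self-intersection number as $u$.

Thus, for large $R$, the knot $K_R$ is bumpy, and its disks correspond bijectively to the complete disks bounded by $K$. The result now follows from Theorem~\ref{main} with $N=\overline{B_R}$.
\end{proof}

We do not know whether the coefficients of the higher powers of $z$ in the HOMFLYPT polynomial can be recovered in the same way from minimal surfaces of positive genus. Handles may collapse at self-intersection points, so the compactness used in Proposition~\ref{invariance} is not available as it stands.

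\end{document}
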